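\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}

\def\P{{\mathbb P}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\F{{\mathbb F}}
\def\CO{{\mathcal O}}
\def\CG{{\mathcal G}}
\newcommand{\pf}{\noindent{\bf Proof}. }
\newcommand{\done}{\hfill$\Box$\medskip}

\begin{document}

\centerline{\bf RATIONAL POINTS OF BOUNDED HEIGHT ON QUARTICS}
\medskip
\centerline{Claude. Autonomous unpublished manuscript}
\bigskip

\tableofcontents

\section{Introduction}

Fano varieties are expected to have many rational points. Harris and
Tschinkel \cite{HT} formulated this expectation as the

\begin{conj}\label{density}
A smooth Fano variety over a number field acquires a Zariski dense set of
rational points over some finite extension.
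\end{conj}

They proved it for smooth quartic hypersurfaces in $\P^n$, $n\ge4$.

There is a much more precise prediction. Recall that a subset of $X(k)$ is
\emph{thin} if it lies in a finite union of sets $f(Y(k))$, where each $Y$
is an integral variety and each $f:Y\to X$ is generically finite onto its
image and has no rational section. For example, a set that is not Zariski
dense is thin. Fix an anticanonical height, normalized relative to $k$, and
for $Z\subset X(k)$ let $N_k(X\setminus Z,B)$ be the number of points of
$X(k)\setminus Z$ of height at most $B$. Manin's conjecture \cite{FMT}, in
its version with thin exceptional sets, includes the following lower bound.

\begin{conj}\label{manin}
If $X$ is a smooth Fano variety over a sufficiently large number field $k$,
then $N_k(X\setminus Z,B)\gg B$ for every thin set $Z\subset X(k)$.
\end{conj}

The field and the exponent are fixed before $Z$ is chosen. It is therefore
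of no use to find many points on one subvariety, or even on the image of one
unirational parametrization of degree greater than one. Our main result is
Conjecture~\ref{manin} with exponent $1/4$, for every smooth quartic of
dimension at least four.

\begin{thm}\label{main}
Let $X\subset\P^n$, $n\ge5$, be a smooth quartic hypersurface over a number
field $k$. There is an extension $K/k$ of degree at most $24$, and at most
$8$ if $n\ge6$, such that for every finite extension $K'/K$ and every thin
set $Z\subset X(K')$ we have
$$
N_{K'}(X\setminus Z,B)\;\gg\;B^{1/4}\qquad\mbox{as }B\to\infty .
$$
In particular, $X(K')$ is not thin.
\end{thm}

This includes quartic fourfolds, which are not known to be unirational in
general.

One would also like to know when no extension is needed. For del Pezzo
surfaces of low degree, the question whether one rational point forces a
dense set of them is raised in \cite[\S2]{HT}. For quartics we prove the

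\begin{thm}\label{onepoint}
Let $X\subset\P^n$, $n\ge5$, be a smooth quartic hypersurface over a number
field $k$, and let $U\subset X$ be the dense open subset defined in
Section~\ref{contact}. Suppose that either

a. $n\ge6$ and there is a point $x\in U(k)$ whose second fundamental form
has at least two positive and two negative eigenvalues at every real place
of $k$; or

b. $X$ contains a line defined over $k$ that meets $U$.

\noindent Then $N_k(X\setminus Z,B)\gg B^{1/4}$ for every thin set
$Z\subset X(k)$.
\end{thm}

The set $U$ is defined geometrically and is compatible with field
extensions. Thus, over every totally imaginary field, the rational points of
a smooth quartic of dimension at least five either lie in the fixed closed
set $X\setminus U$ or are Zariski dense. The geometry behind these
statements also yields the

\begin{thm}\label{unirational}
Over an algebraically closed field of characteristic zero, every smooth
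quartic hypersurface in $\P^n$, $n\ge6$, is unirational.
\end{thm}

We should be clear about what is not achieved. The exponent $1/4$ falls short
of the conjectured one. The method does not apply to quartic threefolds, for
a reason explained at the end of Section~\ref{global}. It also leaves open
the remaining case of Conjecture~\ref{density} in dimension three, the
general sextic double solid.

\section{Quartic hypersurfaces}

We review the earlier results, and the sources of the ideas used below.

\subsection*{Density}
The proof in \cite{HT} extends the ground field until $X$ contains a line,
and then uses the group law on the plane cubics residual to that line.
Bogomolov and Tschinkel \cite{BT} treated double Veronese cones by means of
an elliptic fibration as well. For smooth sextic double solids, Cheltsov and
Tschinkel \cite{CT} have proved potential density on a family of codimension
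three.

\subsection*{Counting}
When $n$ is large, the circle method gives an asymptotic formula. This is
due to Birch \cite{Birch} over $\Q$ and to Skinner \cite{Skinner} over number
fields, for $n\ge48$. Marmon and Vishe \cite{MV} prove the Hasse principle
over $\Q$ for $n\ge29$. Our results are of interest below this range. For
Fano threefolds Manin \cite{Manin} obtained linear lower bounds on open
subsets, but over a field that depends on the open subset.

\subsection*{Unirationality}
Morin proved that the general quartic in $\P^n$ is unirational for $n\ge6$
(see \cite{CM}), and Segre \cite{Segre} found special unirational quartic
threefolds. Massarenti \cite{Mass} proved that a smooth quartic containing a
plane over $k$ is unirational over $k$. Over an algebraically closed field
this covers all smooth quartics with $n\ge7$, so what
Theorem~\ref{unirational} adds is the case of an arbitrary smooth fivefold.

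\subsection*{The method}
A line meeting a quartic three times at one point meets it at one more
point. This construction is classical; see \cite{Segre,CM}. The lines in
question through a given point form a quadric, and the classical proofs
require a section of the resulting quadric bundle over a rational surface.
We do without a section, applying the Hasse--Minkowski theorem to one fiber
at a time and iterating. That a fibration can be handled when its bad fibers
lie in codimension two is the principle of the fibration method
\cite{CSS,Sk}. Our way of avoiding those fibers, by joining two points with
a rational curve, is familiar from work on strong approximation such as
\cite{CX}. The use of simple connectedness to escape thin sets follows
Corvaja and Zannier \cite{CZ}.

\section{Lines of triple contact}\label{contact}

In this section and the next, $k$ is any field of characteristic zero and
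$X=\{F=0\}\subset\P^n$ is a smooth quartic, $n\ge5$. Points are geometric
points unless a field is specified.

Given $x\in X$, choose coordinates in which $x=[1,0,\dots,0]$, and write
\begin{equation}\label{expansion}
F\;=\;z_0^3q_1+z_0^2q_2+z_0q_3+q_4,
\end{equation}
where $q_i$ is a form of degree $i$ in $z_1,\dots,z_n$. The lines through
$x$ are parametrized by $u\in\P^{n-1}$, and on such a line
$$
F(s,tu)\;=\;s^3t\,q_1(u)+s^2t^2q_2(u)+st^3q_3(u)+t^4q_4(u).
$$
We consider the subschemes
$$
Q_x=\{q_1=q_2=0\},\qquad V_x=Q_x\cap\{q_3=0\},\qquad
\Lambda_x=V_x\cap\{q_4=0\}
$$
of $\P^{n-1}$. They parametrize the lines meeting $X$ at $x$ with
multiplicity at least three, those meeting it with multiplicity at least
four, and those contained in $X$. The \emph{second fundamental form} at $x$
is the restriction of $q_2$ to $\{q_1=0\}$. It is a form in $n-1$ variables,
well defined up to a scalar, and we denote its rank by $r(x)$.

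The fourth point of intersection defines a morphism
$$
\rho_x:Q_x\setminus\Lambda_x\longrightarrow X,\qquad
\rho_x(u)=[-q_4(u),\,q_3(u)\,u].
$$
It sends $V_x\setminus\Lambda_x$ to $x$. On $Q_x\setminus V_x$ it is
injective, with inverse the projection from $x$. Let $S_x$ be the closure of
its image; this lies in the tangent hyperplane ${\mathbb T}_xX$.

We call $x$ \emph{ordinary} if $r(x)=n-1$ and $\Lambda_x$ is smooth of
dimension $n-5$. This is an open condition. For $n\ge6$, let $U$ be the set
of ordinary points.

For $n=5$ we need a smaller set. Put $\Sigma_0=\{x:r(x)\le2\}$. Let
$\Sigma_1$ be the set of $x$ such that ${\mathbb T}_xX$ contains a
two-dimensional component of $\Sigma_0$ other than a plane, and let
$\Sigma=\Sigma_0\cup\Sigma_1$. This is a closed set defined over $k$. We
obtain $U$ from the set of ordinary points by deleting $\Sigma$ and the
closure of the set of $x\notin\Sigma$ for which $\rho_x^{-1}(\Sigma)$ is
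infinite.

We will see in the next section that $U$ is never empty.
Theorems~\ref{main} and \ref{onepoint} will both follow from the basic

\begin{thm}\label{basic}
Let $k$ be a number field and $x\in U(k)$. Suppose that $V_x$ has a smooth
$k_v$-point for every real place $v$ and, if $n=5$, for every finite place
$v$. Then $N_k(X\setminus Z,B)\gg B^{1/4}$ for every thin set
$Z\subset X(k)$.
\end{thm}

The key step is to show that the points $y\in X(k)$ for which $Q_y$ has a
rational point are Zariski dense. Each of the corresponding rational
varieties $S_y$ carries $\gg B^{1/4}$ points of height at most $B$, and a
general one is not swallowed by a given thin set.

\section{A dimension calculation}\label{geometry}

We use three standard facts.

First, by the Lefschetz theorems $X$ is simply connected and its homogeneous
coordinate ring is factorial. In particular, every divisor on $X$ has degree
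divisible by $4$.

Second, the Gauss map of $X$ is finite, and its differential at $x$ has rank
$r(x)$. In characteristic zero, the restriction of a finite map to any
subvariety is generically an immersion. Hence
\begin{equation}\label{rank}
\dim\{x\in X:r(x)\le j\}\;\le\;j .
\end{equation}

Third, every line $\ell\subset X$ through a general point is \emph{free},
that is, has globally generated normal bundle; and the evaluation map from
the universal family of free lines to $X$ is smooth \cite[II.3]{Kollar}. The
normal bundle of a line has degree $n-5$ and embeds in $\CO(1)^{n-1}$, so for
a free line it is $\CO(1)^{n-5}\oplus\CO^3$. The tangent space
$H^0(N_{\ell/X}(-1))$ to $\Lambda_x$ at a free line therefore has dimension
$n-5$. As $\Lambda_x$ is cut out by four equations in $\P^{n-1}$, it is
nonempty and smooth of dimension $n-5$ for general $x$. Together with
(\ref{rank}), this shows that \emph{a general point of $X$ is ordinary}.

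\begin{lm}\label{ordinary}
Let $x$ be an ordinary point. Then

a. $Q_x$ is a smooth quadric of dimension $n-3$, and $V_x$ is reduced and
connected of pure dimension $n-4$;

b. $\rho_x$ extends to a morphism on the blow-up $\tilde Q_x$ of $Q_x$ along
$\Lambda_x$, which contracts the proper transform $\tilde V_x\cong V_x$ to
$x$ and maps the fiber over each $[\ell]\in\Lambda_x$ isomorphically onto
$\ell$; and

c. $x\in S_x$, and the Zariski tangent space of $S_x$ at $x$ is all of
$T_xX$.
\end{lm}

\pf The forms $q_1,\dots,q_4$ are a regular sequence, so $V_x$ is a complete
intersection of dimension $n-4\ge1$ and is connected. Each of its components
meets the smooth Cartier divisor $\Lambda_x$, along which $V_x$ is smooth.
Thus $V_x$ is generically reduced, and being Cohen--Macaulay it is reduced.

The blow-up $\tilde Q_x$ is the variety of pairs consisting of a line
$u\in Q_x$ and a point $[s,tu]$ on it with $sq_3(u)+tq_4(u)=0$. The locus
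$t=0$ is $\tilde V_x$, and part b follows.

In the affine chart $z_0=1$ we have $\rho_x(u)=-(q_3(u)/q_4(u))\,u$. At a
smooth point $u$ of $V_x\setminus\Lambda_x$, the form $q_3$ vanishes to order
one on $Q_x$, so the image of $d\rho_x$ is the direction $u$. These points
are dense in $V_x$. They span the hyperplane $\{q_1=0\}$, since the ideal
$(q_1,q_2,q_3)$ of the reduced scheme $V_x$ contains no linear forms but the
multiples of $q_1$. This proves part c. \done

We now fix the residual point and let the point of contact vary. For
$z\in X$, let $\partial_z$ be differentiation in the direction of a vector
representing $z$, and put
$$
P_z\;=\;\{F=\partial_zF=\partial_z^2F=0\}\;\subset\;X .
$$
A point $x\ne z$ lies in $P_z$ exactly when the line $\overline{xz}$ belongs
to $Q_x$.

\begin{lm}\label{polar}
We have $\dim P_z\le n-2$ for all $z$, and $\dim P_z\le n-3$ if $r(z)>0$.
\end{lm}

\pf Take the expansion (\ref{expansion}) at $z$, so that
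$$
\partial_zF=3z_0^2q_1+2z_0q_2+q_3,\qquad \partial_z^2F=2(3z_0q_1+q_2).
$$
These are nonzero forms of degree less than $4$, which gives the first bound.

Suppose that $P_z$ contains a divisor of $X$. By factoriality the two forms
have a common factor in the coordinate ring of $X$. Their degrees being less
than $4$, they have a common irreducible factor $g$ as polynomials.

If $g$ does not involve $z_0$, it divides $q_1$ and $q_2$, so $q_1$ divides
$q_2$. If it does involve $z_0$, write $\partial_zF=gh$. Then $g$ divides
$(\partial_zg)h$, hence divides $h$. So $g^2$ divides a cubic, and $g$ is
linear. The quotient $(3z_0q_1+q_2)/g$ is then a linear form not involving
$z_0$, and it divides $q_1$ and $q_2$. In both cases $r(z)=0$. \done

\begin{prop}\label{sigma}
Let $n=5$. Then

a. $\dim\Sigma\le2$;

b. for every $x\notin\Sigma$, the quadric surface $Q_x$ is integral and has
a smooth point $u\notin\Lambda_x$ with $\rho_x(u)\notin\Sigma$; and

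c. $U$ is nonempty.
\end{prop}

\pf By (\ref{rank}), $\dim\Sigma_0\le2$. A surface in $\P^5$ other than a
plane lies in at most a pencil of hyperplanes. Since the Gauss map is finite,
$\dim\Sigma_1\le1$.

Let $x\notin\Sigma$. Then $r(x)\ge3$, so $Q_x$ is integral. We have
$\Lambda_x\ne Q_x$, as otherwise the cone over $Q_x$ would be a divisor of
degree $2$ on $X$. If $V_x=Q_x$, then $\rho_x$ is constant with value $x$,
and part b holds. Otherwise $S_x$ is an irreducible surface in
${\mathbb T}_xX$. It is not a plane, since it projects from $x$ onto $Q_x$.
If $S_x$ were contained in $\Sigma$, it would be a component of $\Sigma_0$,
and $x$ would belong to $\Sigma_1$. So a general $u\in Q_x$ satisfies part b.

Finally, consider the pairs $(x,z)$ with $z\in\Sigma$ and $x\in P_z$. By
(\ref{rank}) only finitely many $z$ have $r(z)=0$, so by Lemma~\ref{polar}
these pairs form a set of dimension at most $4$. A general $x\in X$ thus lies
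on $P_z$ for only finitely many $z\in\Sigma$. If moreover $x\notin\Sigma$,
each element of $\rho_x^{-1}(\Sigma)$ is the line joining $x$ to one of these
points. This proves part c. \done

\section{The local argument}\label{local}

Let $k$ be a number field and $v$ a place of $k$. To iterate the
construction it is not enough that $Q_x$ have a $k_v$-point: the residual
point must have the same property, and so on indefinitely.

Accordingly, call a $v$-adically open subset $\Omega\subset U(k_v)$
\emph{stable} if for each $x\in\Omega$ there is a $k_v$-point $u$ of
$Q_x\setminus\Lambda_x$ with $\rho_x(u)\in\Omega$. A union of stable sets is
stable. We denote the largest stable set by $\Omega_v$.

\begin{prop}\label{stable}
a. If $v$ is complex, or if $v$ is finite and $n\ge6$, then
$\Omega_v=U(k_v)$.

b. If $x\in U(k_v)$ and $V_x$ has a smooth $k_v$-point, then $x\in\Omega_v$.

c. Let $n=5$. For all but finitely many $v$, the set $\Omega_v$ contains
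every point of $U(k_v)$ whose reduction does not lie on the reduction of
$\Sigma$.
\end{prop}

\pf a. Let $x\in U(k_v)$. A quadratic form in at least five variables over a
$p$-adic field is isotropic, so in either case $Q_x(k_v)$ is nonempty, hence
Zariski dense. By Lemma~\ref{ordinary} the open set $\rho_x^{-1}(U)$ is
nonempty, and so it has a $k_v$-point. Thus $U(k_v)$ is stable.

b. Let $\Omega$ be the set of such $x$. The forms $q_1,q_2,q_3$ have
independent differentials at a smooth point of $V_x$, so $\Omega$ is open by
the implicit function theorem. If $x\in\Omega$, the $k_v$-points are Zariski
dense in some component of $V_x$. We may therefore choose $u\in V_x(k_v)$
outside $\Lambda_x$, and then $\rho_x(u)=x\in\Omega$.

c. Spread out $X$ and $\Sigma$ over a ring of $S$-integers in which $2$ is
invertible and over which $X$ is smooth. The conclusion of
Proposition~\ref{sigma}b is a constructible condition on a point $x$ of this
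model, and it holds on the generic fiber of $X\setminus\Sigma$. After
enlarging $S$, it holds on every fiber.

Let $\Omega$ be the set of points of $U(k_v)$ with reduction off $\Sigma$. It
is open. Take $x\in\Omega$, with reduction $\bar x$ over the residue field
$\F_q$. One of a fixed set of forms $G$ defining $\Sigma$ is such that
$G(-q_4(u),q_3(u)u)$ does not vanish identically on the geometrically
integral quadric surface $Q_{\bar x}$. This form has bounded degree, so it
has $O(q)$ zeros in $Q_{\bar x}(\F_q)$, uniformly in $v$ and $\bar x$. On the
other hand, $Q_{\bar x}$ has at least $q^2$ smooth points over $\F_q$.

So once $q$ exceeds a constant depending only on $X$, there is a smooth
$\F_q$-point of $Q_{\bar x}$ at which the form is nonzero. By Hensel's lemma
it lifts to a point $u\in Q_x(k_v)$, and $\rho_x(u)$ is defined and has
reduction off $\Sigma$. Moving $u$ slightly, we may also assume that
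$\rho_x(u)\in U$. Thus $\Omega$ is stable. \done

At a real place there is a simple way to check the hypothesis of part b.

\begin{lm}\label{real}
Let $x\in U(\R)$. If the second fundamental form at $x$ has signature $(a,b)$
with $a,b\ge2$, then $V_x$ has a smooth real point.
\end{lm}

\pf The nonzero real solutions of $q_1=q_2=0$ form a connected manifold
$M\cong S^{a-1}\times S^{b-1}\times\R$, which is Zariski dense in the cone
over $Q_x$. The function $q_3$ on $M$ is odd and not identically zero, so it
takes both signs. Its zero set disconnects $M$, and therefore has real
codimension one. Since $V_x$ is reduced, the points of $M$ over the singular
locus of $V_x$ have codimension at least two. \done

\section{Rational points on quartics}\label{global}

Put
$$
\CG\;=\;\{x\in U(k):x\in\Omega_v\mbox{ for every place }v\}.
$$
The main point is that this set reproduces itself.

\begin{prop}\label{reproduce}
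If $x\in\CG$, then $Q_x(k)\ne\emptyset$, and $S_x$ is contained in the
Zariski closure of $\CG$.
\end{prop}

\pf For each $v$, let $A_v$ be the set of $k_v$-points $u$ of
$Q_x\setminus\Lambda_x$ with $\rho_x(u)\in\Omega_v$. It is open, and it is
nonempty because $\Omega_v$ is stable. By the Hasse--Minkowski theorem, $Q_x$
has a rational point. It is therefore rational over $k$ and satisfies weak
approximation.

Let $A$ be the set of $u\in Q_x(k)$ lying in every $A_v$. Since
$\rho_x(A)\subset\CG$, it suffices to show that $A$ is Zariski dense in
$Q_x$.

If $n\ge6$, then by Proposition~\ref{stable}a the conditions on $u$ are that
it lie in the dense open set $\rho_x^{-1}(U)$, and in $A_v$ for the finitely
many real places $v$. Weak approximation gives the result.

Now let $n=5$. By the definition of $U$, the subset
$$
E\;=\;\Lambda_x\cup\rho_x^{-1}(\Sigma)
$$
of the quadric surface $Q_x\subset\P^3$ is finite. Let $u_0$ be any rational
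point of $\rho_x^{-1}(U)$. Such points are Zariski dense, and we claim that
$u_0$ lies in the Zariski closure of $A$.

Since $\rho_x(u_0)\notin\Sigma$, Proposition~\ref{stable}c shows that
$u_0\in A_v$ for all $v$ outside a finite set $S$. By weak approximation,
choose $u_1\in Q_x(k)$ lying in $A_v$ for all $v\in S$, and lying neither in
$E$ nor in the tangent plane to $Q_x$ at $u_0$. Then \emph{at every place
$v$, at least one of $u_0$ and $u_1$ belongs to $A_v$}.

The line $\overline{u_0u_1}$ meets $Q_x$ only at these two points, neither of
which is in $E$. A general plane over $k$ through this line therefore cuts
out a smooth conic $C\cong\P^1$ disjoint from $E$. The image $\rho_x(C)$ is a
closed subvariety of $X$ disjoint from $\Sigma$, so their reductions are
disjoint at almost all places. By Proposition~\ref{stable}c, there is a finite
set $S'$ of places such that every $u\in C(k)$ with $\rho_x(u)\in U$ lies in
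$A_v$ for all $v\notin S'$.

For $v\in S'$, the open set $A_v\cap C(k_v)$ is nonempty, since it contains
$u_0$ or $u_1$. Weak approximation on $C$ gives infinitely many $u\in C(k)$
lying in all of these sets. As $\rho_x(u_0)\in U$, all but finitely many of
them satisfy $\rho_x(u)\in U$, and so belong to $A$. Hence the closure of $A$
contains $C$, and with it $u_0$. \done

\begin{cor}\label{dense}
The set $\CG$ is either empty or Zariski dense in $X$.
\end{cor}

\pf Suppose that $\CG\ne\emptyset$, and let $Y$ be an irreducible component
of its closure in $X_{\bar k}$. Choose $x\in\CG$ that is a smooth point of
$Y$ and lies on no other component. The variety $S_x$ is irreducible and
contains $x$, so Proposition~\ref{reproduce} gives $S_x\subset Y$. By
Lemma~\ref{ordinary}c we have $T_xY=T_xX$, and hence $Y=X$. \done

We can now see why threefolds are excluded. For $n=4$ the quadric $Q_x$ is a
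conic, which degenerates to a pair of lines along an ample divisor of $X$. No
complete curve avoids that divisor, so the argument above cannot control the
local solubility of $Q_x$ at large primes.

\section{Thin sets and heights}\label{thin}

It remains to show that a general $S_x$ escapes a given thin set, and to
count its points.

\begin{lm}\label{nolift}
Let $f:Y\to X$ be a finite surjective morphism of degree $e\ge2$ over
$\bar k$, with $Y$ normal and irreducible. For general $x\in X$, the map
$\rho_x$ does not lift to a rational map $Q_x\dashrightarrow Y$.
\end{lm}

\pf Since $X$ is simply connected, $f$ is branched along a nonempty divisor
$D$, which is ample. The points of $D$ are exactly those with fewer than $e$
preimages. For ordinary $x\notin D$, consider the finite cover
$$
Y\times_X\tilde Q_x\longrightarrow\tilde Q_x .
$$
It is generically \'etale of degree $e$, because $x\in S_x$. A rational lift
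of $\rho_x$ extends to a section of this cover, because $\tilde Q_x$ is
normal. The degrees of the components dominating $\tilde Q_x$ are the same
for general $x$ as for the geometric generic point $\eta$ of $X$.

Suppose that the lemma fails. Then there is a lift
$\sigma:\tilde Q_\eta\to Y$. By Lemma~\ref{ordinary}, $\tilde V_\eta$ is
connected and is contracted to $\eta$, so $\sigma$ sends it to a single point
of $f^{-1}(\eta)$. As $Y$ is irreducible, the absolute Galois group of
$\bar k(X)$ permutes the $e$ points of $f^{-1}(\eta)$ transitively. Thus
$\sigma$ has $e$ distinct conjugates.

It follows that for general $x$ there are $e$ distinct lifts
$\tilde Q_x\to Y$. They take distinct values at each point not mapping to
$D$, since over the connected open set of such points they are distinct
sections of an \'etale cover. Restricting them to the exceptional fibers of
$\tilde Q_x$, we find that for every line $\ell\subset X$ through a general
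point, the cover $f^{-1}(\ell)\to\ell$ has $e$ distinct sections.

Now let ${\mathcal L}\to X$ be the universal family of free lines. This map
is smooth, so $Y\times_X{\mathcal L}$ is normal. In characteristic zero it
follows that $f^{-1}(\ell)$ is a normal curve for a general free line $\ell$.
Its $e$ sections are then disjoint, and every point of $\ell$ has $e$
preimages. But $\ell$ meets $D$, a contradiction. \done

Let $H$ denote the standard height on projective space, relative to $k$.

\begin{lm}\label{count}
Let $Q\subset\P^{d+1}$ be a smooth quadric of dimension $d\ge2$ with
$Q(k)\ne\emptyset$, and let $Z\subset Q(k)$ be thin. Then
$$
\#\{u\in Q(k)\setminus Z:H(u)\le T\}\;\gg\;T^d\qquad\mbox{as }T\to\infty .
$$
\end{lm}

\pf We have $-K_Q=\CO_Q(d)$. For $Z=\emptyset$ the lemma follows from the
theorem of Franke, Manin and Tschinkel \cite{FMT}: on a flag variety $G/P$ of
Picard rank $t$, the number of rational points of anticanonical height at
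most $B$ has order $B(\log B)^{t-1}$.

In general, by \cite[Theorem 3.5.3]{Serre} there is a finite set $S$ of
places such that $Z$ is not dense in $Q_S=\prod_{v\in S}Q(k_v)$. Let
$O\subset Q_S$ be a nonempty open set missing $Z$, and let $G$ be the special
orthogonal group of $Q$. By Witt's theorem $\prod_{v\in S}G(k_v)$ acts
transitively on $Q_S$, and $G(k)$ is dense in this group by the Cayley
parametrization. Since $Q_S$ is compact, it is covered by finitely many
translates $g_1O,\dots,g_sO$ with $g_i\in G(k)$. So every point of $Q(k)$ is
carried into $Q(k)\setminus Z$ by one of the maps $g_i^{-1}$. These maps
change heights by a bounded factor, and the lemma follows. \done

\noindent{\bf Proof of Theorem~\ref{basic}}. By Proposition~\ref{stable}a
and b, the given point belongs to $\CG$. Hence $\CG$ is Zariski dense, by
Corollary~\ref{dense}.

Let $Z\subset X(k)$ be thin. After normalizing the covers involved, we may
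write
$$
Z\;\subset\;Z_0(k)\cup\bigcup_{i=1}^sf_i(Y_i(k)).
$$
Here $Z_0\subsetneq X$ is closed, each $Y_i$ is normal and geometrically
irreducible, and each $f_i$ is finite and surjective of degree at least two.
(An integral cover that is not geometrically irreducible contributes only to
$Z_0$.) Choose $y\in\CG\setminus Z_0$ general enough for Lemma~\ref{nolift}
to apply to every $f_i$.

Since $y\in S_y$, we have $S_y\not\subset Z_0$. None of the covers $f_i$
acquires a rational section when pulled back by $\rho_y$. Therefore
$$
Z'\;=\;V_y(k)\cup\{u\in(Q_y\setminus V_y)(k):\rho_y(u)\in Z\}
$$
is a thin subset of $Q_y(k)$. By Proposition~\ref{reproduce} and
Lemma~\ref{count}, there are $\gg T^{n-3}$ points $u\in Q_y(k)\setminus Z'$
with $H(u)\le T$.

Their images under $\rho_y$ are distinct points of $X(k)\setminus Z$. Since
$\rho_y$ is given by quartic forms, these images have $H\ll T^4$. As
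$-K_X=\CO_X(n-3)$, their anticanonical height is $\ll T^{4(n-3)}$. Taking
$T^{4(n-3)}$ to be a small constant multiple of $B$ proves the theorem. \done

\noindent{\bf Proof of Theorem~\ref{onepoint}}. In case a, combine
Theorem~\ref{basic} with Lemma~\ref{real}. In case b, let $\ell$ be the line
and choose $x\in\ell(k)\cap U$. Then $[\ell]$ is a rational point of
$\Lambda_x$, along which $V_x$ is smooth, so Theorem~\ref{basic} applies.
\done

\noindent{\bf Proof of Theorem~\ref{main}}. A general line in $\P^n$ defined
over $k$ meets $X$ in four points of $U$. This gives a point $x\in U(k_1)$
with $[k_1:k]\le4$.

If $n\ge6$, take $K=k_1(\sqrt{-1})$. No finite extension of $K$ has a real
place, so Theorem~\ref{basic} applies over each of them.

If $n=5$, then $V_x$ is a reduced curve of degree $6$. A general hyperplane
section gives a smooth point of $V_x$ over an extension $K/k_1$ of degree at
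most $6$. Again Theorem~\ref{basic} applies over every finite extension of
$K$. \done

\section{An example: diagonal quartics}

For a diagonal equation the hypotheses can be checked by inspection.

\begin{cor}
Let $X\subset\P^n$, $n\ge6$, be given by $\sum_{i=0}^na_iz_i^4=0$, with
$a_i\in k^*$. Suppose that at each real place of $k$, at least three of the
$a_i$ are positive and at least three are negative. Suppose also that $X$ has
a rational point $x$ for which no nonempty proper subsum of $\sum a_ix_i^4$
vanishes. Then $X(k)$ is Zariski dense, and
$N_k(X\setminus Z,B)\gg B^{1/4}$ for every thin set $Z$.
\end{cor}

\pf All the $x_i$ are nonzero, so after rescaling we may assume that
$x=[1,\dots,1]$. Represent the lines through $x$ by nonzero vectors
$u=(u_0,\dots,u_n)$ with $u_0=0$. Then
$$
q_j(u)\;=\;\binom4j\sum_{i=0}^na_iu_i^j .
$$
The second fundamental form is a multiple of the form induced by
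$\sum a_iu_i^2$ on $x^\perp/x$. It is therefore nondegenerate, with at least
two eigenvalues of each sign at every real place.

Suppose that $dq_1,\dots,dq_4$ are dependent at a point $u\in\Lambda_x$. Then
some nonzero polynomial $g$ of degree at most $3$ vanishes at
$u_1,\dots,u_n$. The equations of $\Lambda_x$, together with $\sum a_i=0$,
say that
$$
\sum_{i=0}^na_ih(u_i)\;=\;0
$$
for every polynomial $h$ of degree at most $4$. Taking $h=g$, we find that
$g(u_0)=0$ as well. So the $u_i$ take either two or three distinct values.
Now take $h$ equal to $1$ at one of these values and to $0$ at the others.
The result is a vanishing proper subsum, contrary to hypothesis.

Hence $x$ is ordinary, and Theorem~\ref{onepoint}a applies. \done

For instance, the point $[1,\dots,1]$ on the fivefold
$$
4(z_0^4+z_1^4+z_2^4)\;=\;3(z_3^4+z_4^4+z_5^4+z_6^4)
$$
satisfies these conditions. Outside any thin set, this equation has
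$\gg T^{3/4}$ primitive integer solutions with $\max|z_i|\le T$.

\section{Other fields}

Over the function field of a surface, the theorem of Tsen and Lang takes the
place of Hasse--Minkowski, at the cost of one more variable.

\medskip
\noindent{\bf Proof of Theorem~\ref{unirational}}. Choose an ordinary point
$x$ and a general quadric surface obtained as a linear section of $Q_x$. The
closure of its image under $\rho_x$ is a rational surface $R\subset X$ meeting
$U$. Let
$$
W\;=\;\{(p,u):p\in R,\ u\in Q_p\}.
$$
The generic fiber of $W\to R$ is a smooth quadric in $n-1\ge5$ variables over
the $C_2$ field $k(R)$, so it has a rational point. The unique component $W_0$
of $W$ dominating $R$ is therefore a rational variety, of dimension $n-1$.

The fibers of $W\to R$ have dimension $n-3$, except over the finitely many
points with $r(p)=0$, where they have dimension $n-2$. Any other component of
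$W$ thus has dimension at most $n-2$.

Let $z\in X$ be general; in particular, $z\notin R$. The projective surface
$R$ meets $P_z$, which is cut out on $X$ by two equations. For a point $p$ of
the intersection, the line $u=\overline{pz}$ belongs to $Q_p$.

We claim that this line does not lie in $X$. All lines of $X$ through $z$ are
free. The free lines through any given point form a family of dimension at
most $n-5$, so those meeting $R$ sweep out a set of dimension at most
$2+(n-5)+1=n-2$. This set does not contain the general point $z$, and the
claim follows.

Hence $z=\rho_p(u)$, and the map $(p,u)\mapsto\rho_p(u)$ is dominant on some
component of $W$. For dimension reasons that component is $W_0$. \done

\end{document}
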